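\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\m}{\mathbf{m}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\Exc}{Exc}

\title[Projections of non-flat measures]{Projections of non-flat measures: a converse to Marstrand's theorem}
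\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Kaufman's form of Marstrand's theorem, almost every projection of a planar measure $\mu$ is absolutely continuous if the Riesz potential $\int |x-y|^{-1}d\mu(y)$ is finite $\mu$-almost everywhere. We prove a converse for all measures that are doubling and have no tangent measure supported on a line at typical points: wherever the potential truncated at scale $r$ grows faster than a fixed power of $\log\log(1/r)$, almost every projection is singular. No self-similarity, randomness, finiteness of length or bound on densities is assumed. In particular, if $\mu$ is weakly porous on lines and $\mu(B(x,r))\approx r\log^{-\gamma}(1/r)$, then typical projections change from singular to absolutely continuous at $\gamma=1$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Background and definitions}

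A geometric irregularity that recurs at many scales tends to make a measure singular. Porosity is the model case: Shmerkin \cite{Shmerkin} used martingales along the dyadic cubes containing a typical point to show that weakly mean porous measures have less than full dimension. This article asks when an irregularity of this kind makes the \emph{projections} of a measure singular.

Let $\mu$ be a finite Borel measure on $\R^2$, and write
\[
U(\mu,x,r)=\int\frac{d\mu(y)}{\max(|x-y|,r)},\qquad U(\mu,x)=\lim_{r\to0}U(\mu,x,r)
\]
for its truncated and full \textbf{Riesz potentials}. Two classical theorems frame the problem. The first is due to Marstrand \cite{Marstrand} and, in this form, to Kaufman \cite{Kaufman}: if $U(\mu,x)<\infty$ for $\mu$-almost all $x$, then almost every orthogonal projection of $\mu$ is absolutely continuous (apply \cite[Theorem 9.7]{Mattila} to the restrictions of $\mu$ to the sets where $U$ is bounded). The second is due to Besicovitch \cite{Besicovitch}: if $\mu$ is carried by a purely unrectifiable set of finite length, then almost every projection is singular.

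There is a wide gap between the two. If $\mu(B(x,r))\approx r\log^{-\gamma}(1/r)$, then the first theorem applies for $\gamma>1$ and the second for $\gamma\le0$. Inside the gap, the results we know of concern particular constructions. Joyce and M\"orters \cite{JM} gave an example with null projections. Peres and Solomyak \cite{PS} used random sets to show that Marstrand's integral condition on the gauge cannot be weakened. Recently Chang, D\k{a}browski and Del Nin \cite{CDD} obtained sharp estimates for a family of random non-homogeneous Cantor sets. Our aim is to show that singularity throughout this range of $\gamma$ is a general phenomenon, forced by a simple local condition.

For $x\in\supp\mu$ and $r>0$ let
\[
\beta(\mu,x,r)=\inf_V\frac1{\mu(B(x,2r))}\int_{B(x,r)}\frac{\dist(y,V)^2}{r^2}\,d\mu(y),
\]
where $V$ ranges over all affine lines and balls are closed. We say that $\mu$ is \textbf{non-flat} if
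\[
\liminf_{r\to0}\beta(\mu,x,r)>0\quad\text{for $\mu$-almost every }x .
\]
Taking $V$ through $x$ shows that $\beta(\mu,x,r)\le\mu(B(x,r))/\mu(B(x,2r))$. A standard compactness argument then shows that $\mu$ is non-flat exactly when, at almost every point, it is doubling and has no tangent measure supported on a line. The condition is invariant under invertible affine maps, and it says nothing about the size of the ratios $\mu(B(x,r))/r$.

\subsection{Projections of non-flat measures}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\mu$ be a non-flat finite Borel measure on $\R^2$, and let
\[
X=\Big\{x:\ \limsup_{r\to0}\frac{U(\mu,x,r)}{(\log\log(1/r))^{125}}>0\Big\}.
\]
Then almost every orthogonal projection of $\mu|_X$ is singular with respect to length.
\end{theorem}

For a measure such as length on the four-corner Cantor set, $U(\mu,x,r)$ has order $\log(1/r)$. Thus the theorem moves the frontier of singularity from logarithmic growth of the potential down to a power of $\log\log$, while bounded potential gives absolute continuity.

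\begin{remark}
Suppose that $\mu$ is non-flat and $\gamma<1$, and that for almost every $x$ we have $\mu(B(x,2^{-k}))\ge2^{-k}k^{-\gamma}$ for a set of $k$ of positive upper density. Then $X$ has full measure, so almost all projections of $\mu$ are singular. This fails for every $\gamma>1$.
\end{remark}

\begin{remark}
Quantitative forms of Besicovitch's theorem have been studied intensively. The general results of Tao \cite{Tao} and D\k{a}browski \cite{Dabrowski} assume Ahlfors regularity, or a multiscale version of it, and give a gain of at most an iterated logarithm of the number of scales. Power gains are known under self-similarity; see \cite{NPV} and the recent preprints \cite{JMMR,FourCorner}. Tasso \cite{Tasso} extended the qualitative theorem to measures with atomic slices. The preceding remark needs a gain of nearly the first power of the number of scales, for measures with none of these structures.
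\end{remark}

\begin{remark}
Theorem \ref{thm:main} falls short of an exact dichotomy, since it does not cover potentials that diverge extremely slowly. The exponent $125$ has no significance. Also, the theorem concerns measures: it does not claim that the support of $\mu$ has null projections. See \S\ref{subsec:questions}.
\end{remark}

\subsection{Projections of weakly porous measures}

In analogy with \cite{Shmerkin}, we call $\mu$ \textbf{weakly porous on lines} if for $\mu$-almost every $x$ there are $0\le\e<\alpha$ with the following property. For all small $r$, every line through $x$ contains a point $y$ such that
\[
B(y,\alpha r)\subset B(x,r)\quad\text{and}\quad\mu(B(y,\alpha r))\le\e\,\mu(B(x,r)).
\]
Length on a line has this property with $\e=\alpha$, so the restriction $\e<\alpha$ is the weakest reasonable one.

\begin{corollary}\label{cor:porous}
Let $\mu$ be weakly porous on lines. Suppose that the lower and upper limits of $\mu(B(x,r))\,r^{-1}\log^{\gamma}(1/r)$ as $r\to0$ are positive and finite for $\mu$-almost every $x$. Then almost every projection of $\mu$ is singular if $\gamma<1$, and absolutely continuous if $\gamma>1$.
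\end{corollary}

The proof of Theorem \ref{thm:main} follows the intuition behind the random examples. The densities of a projection at successive scales form a martingale. If distant pieces of $\mu$ contributed independently to its increments, its quadratic variation would be at least of the order of the Riesz potential, and it could not converge to a finite positive limit. For a deterministic measure the contributions may cancel, as they do in the directions in which the four-corner set tiles an interval. Orthogonality on average over directions does not settle the matter, because the averages may be dominated by a small set of lines.

We deal with this in three steps. First, a complex-analytic argument based on Menger curvature shows that small pieces of $\mu$, taken on their own, develop large projected density. Second, we record this growth in bounded test functions, built from stopped martingales. Third, we show that distant parts of $\mu$ have negligible correlation with these test functions. As the direction turns, a distant piece slides across a test function that stays frozen, and non-flatness makes its Fourier transform small along most rays. This last estimate bounds the \emph{absolute value} of the correlation, so it survives restriction to an arbitrary set of directions.

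\subsection{Organization of the paper}

Section \ref{sec:notation} fixes notation and relates curvature to projections. Section \ref{sec:fourier} contains the Fourier estimate. In Section \ref{sec:dyadic} we state a dyadic version of the main result, Theorem \ref{thm:dyadic}, and derive Theorem \ref{thm:main} and Corollary \ref{cor:porous} from it. Theorem \ref{thm:dyadic} is proved in Section \ref{sec:proof}. Section \ref{sec:final} has examples and open questions.

\section{Notation and preliminaries}\label{sec:notation}

\subsection{Squares and projections}

A half-open dyadic square or interval of side $2^{-k}$ has \textbf{level} $k$. A square $Q$ has side $\ell(Q)$, level $k(Q)$ and centre $z_Q$, and $\DD_k(x)$ is the square of level $k$ containing $x$. If $\nu(Q)>0$, we let $\var(\nu,Q)$ be the smallest eigenvalue of the covariance matrix of $\nu|_Q/\nu(Q)$, divided by $\ell(Q)^2$. Equivalently,
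\[
\var(\nu,Q)=\inf_V\frac1{\nu(Q)}\int_Q\frac{\dist(y,V)^2}{\ell(Q)^2}\,d\nu(y).
\]
We set $\var(\nu,Q)=0$ if $\nu(Q)=0$. Lebesgue measure on $\R$ is denoted by $|\cdot|$, and $\langle\psi,\rho\rangle$ is the integral of $\psi$ against a measure or function $\rho$. We write $A\lesssim B$ for $A\le CB$; in this section $C$ is absolute.

Up to scaling and with one exception, the orthogonal projections are the maps $\pi_t(x)=x_1+tx_2$, $t\in\R$. We will often use the elementary bound
\begin{equation}\label{eq:transversal}
|\{t\in[-1,1]:|\pi_tz|\le r\}|\lesssim \frac{r}{\max(|z|,r)} .
\end{equation}
The maximal function of a finite measure $\rho$ on $\R$ is
\[
\MM\rho(s)=\sup_{r>0}\frac{\rho((s-r,s+r))}{2r}.
\]
It is lower semicontinuous and finite Lebesgue almost everywhere. Finally, we fix a smooth even probability density $\varphi$ supported on $[-1,1]$, and put $\varphi_r(s)=r^{-1}\varphi(s/r)$.

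\subsection{Curvature and projections}

The \textbf{curvature} of $\nu$ is
\[
\curv(\nu)=\iiint R(x,y,z)^{-2}\,d\nu(x)\,d\nu(y)\,d\nu(z),
\]
where $R(x,y,z)$ is the circumradius. Identify $\R^2$ with $\mathbb C$. If $\nu$ has a bounded density and compact support, then Melnikov's identity \cite{Melnikov} gives
\begin{equation}\label{eq:melnikov}
\int\Big|\int\frac{d\nu(y)}{x-y}\Big|^2d\nu(x)=\frac16\curv(\nu).
\end{equation}

\begin{lemma}\label{lem:curv-lower}
For any finite measure $\nu$,
\[
\curv(\nu)\gtrsim\sum_{Q\text{ dyadic}}\var(\nu,Q)^2\,\nu(Q)^3\,\ell(Q)^{-2}.
\]
\end{lemma}
\begin{proof}
A triangle $xyz$ of area $A$ and diameter $D$ satisfies
\[
R(x,y,z)^{-2}\ge16A^2D^{-6}\gtrsim A^2\sum_{Q\ni x,y,z}\ell(Q)^{-6}.
\]
For three independent points with a common law of covariance $\Sigma$ we have $\EE A^2=\frac32\det\Sigma$. Apply this to each $\nu|_Q/\nu(Q)$.
\end{proof}

Chang and Tolsa \cite{CT} bounded curvature in terms of the $L^2$ norms of the projections in an interval of directions. We need a bound that allows each point its own exceptional set of directions. It comes from the classical two-constants theorem, applied with the direction as a complex variable.

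\begin{lemma}\label{lem:curv-upper}
Let $\nu$ have a bounded, compactly supported density $f$, and let $f_t(s)=\int f(s-tv,v)\,dv$ be the density of $\pi_t\nu$. Let $0<b\le U$. Suppose that $\nu$-almost every $x$ satisfies
\[
U(\nu,x)\le U\quad\text{and}\quad|\{t\in[-1,1]:f_t(\pi_tx)>b\}|\le1/25 .
\]
Then $\curv(\nu)\lesssim b^{3/2}U^{1/2}\nu(\R^2)$.
\end{lemma}
\begin{proof}
Let $\omega$ be harmonic measure for the upper half-plane at $\lambda_0=i/8$. For $x$ as in the statement,
\[
\omega\{t\in\R:f_t(\pi_tx)>b\}\le\frac{8}{25\pi}+\frac1{4\pi}<\frac14 .
\]
A change of variables gives
\[
\int f_t(\pi_tx)\,d\omega(t)=\frac1\pi\int\frac{|x_2-y_2|/8}{(x_1-y_1)^2+(x_2-y_2)^2/64}\,d\nu(y)\lesssim U .
\]
Let $O_x$ be the outer function with boundary modulus $\max(f_t(\pi_tx),b)^{-1/2}$ and $O_x(\lambda_0)>0$. Jensen's inequality, on a set of $\omega$-measure $1/4$ containing $\{t:f_t(\pi_tx)>b\}$, yields
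\begin{equation}\label{eq:outer}
O_x(\lambda_0)^{-2}=\exp\int\log\max(f_t(\pi_tx),b)\,d\omega(t)\lesssim b^{3/4}U^{1/4}.
\end{equation}

For unit vectors $u,w\in L^2(\nu)$ and $\e>0$, consider
\[
B(\lambda)=\iint\frac{O_x(\lambda)u(x)\,O_y(\lambda)w(y)}{x_1-y_1+\lambda(x_2-y_2)+i\e\operatorname{sgn}(x_2-y_2)}\,d\nu(x)\,d\nu(y).
\]
This is a bounded analytic function on the upper half-plane. When $\lambda=t$ is real, the reciprocal of the denominator is $(s\mp i\e)/(s^2+\e^2)$, where $s=\pi_t(x-y)$. Convolution with either of $s/(s^2+\e^2)$ and $\e/(s^2+\e^2)$ has norm at most $\pi$ on $L^2(\R)$. The second kernel is positive, so its variable sign can be removed by taking absolute values. Moreover, Cauchy--Schwarz on the fibres of $\pi_t$ shows that
\[
\|\pi_t(|O_\cdot(t)u|\,\nu)\|_2^2\le\int|O_x(t)u(x)|^2f_t(\pi_tx)\,d\nu(x)\le1,
\]
and likewise for $w$. Hence $|B|\le2\pi$ almost everywhere on $\R$, and so $|B(\lambda_0)|\le2\pi$.

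Let $\e\to0$ and use \eqref{eq:outer}. We find that the kernel $(x_1-y_1+\lambda_0(x_2-y_2))^{-1}$ defines an operator of norm $\lesssim b^{3/4}U^{1/4}$ on $L^2(\nu)$. Now apply \eqref{eq:melnikov} to the image of $\nu$ under $x\mapsto x_1+\lambda_0x_2$. This linear map changes circumradii by a bounded factor, so the lemma follows.
\end{proof}

\section{Martingales and estimation of the Fourier transform}\label{sec:fourier}

Khalil \cite{Khalil} proved that measures which do not concentrate near affine subspaces have polynomial Fourier decay outside a sparse set of frequencies; see also \cite{BKS}. We need a weaker statement of this type, but for a restriction of the measure and under an assumption on most scales only. We give a direct proof.

\begin{prop}\label{prop:fourier}
Given $c\in(0,1)$, there are an integer $h\ge10$ and constants $\kappa\in(0,1/20)$ and $C$ with the following property. Let $T$ be a multiple of $20h$ and put $m=1.1T/h$. Let $q$ be a square of level $l$, and let $E\subset q$ be a Borel set such that every $x\in E$ satisfies
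\[
\var(\mu,\DD_{l+ih}(x))\ge c\quad\text{for at least $0.98m$ values of }i\in\{0,\dots,m-1\}.
\]
Then there is a set $\Exc(q)\subset[-1,1]$ with $|\Exc(q)|\le C2^{-\kappa T}$ such that
\[
|\widehat{\pi_t(\mu|_E)}(\xi)|\le2^{-\kappa T}\mu(q)
\]
whenever $t\in[-1,1]\setminus\Exc(q)$ and $2^{l+0.9T}\le|\xi|\le2^{l+1.1T}$.
\end{prop}
\begin{proof}
We may assume that $l=0$ and $\mu(q)=1$. Put $\Lambda=2^h$ and $p=\Lambda^2$, with $h$ large and chosen below. Let $X_1,\dots,X_p$ be independent with law $\mu|_q$, and let $\mathcal F_i$ be generated by the squares $\DD_{ih}(X_1),\dots,\DD_{ih}(X_p)$. Call step $i$ \emph{good} if at least half of these squares have $\var\ge c$, and \emph{bad} otherwise. Fix $z\in\R^2$ and set
\[
Y_i=\EE(X_1+\dots+X_p\,|\,\mathcal F_i),\qquad W_i=(\Lambda^{1-i}+|Y_i-z|)^{-3/2}.
\]

Condition on $\mathcal F_i$. The vector $Z=\Lambda^{i-1}(Y_{i+1}-Y_i)$ is $p^{-1/2}$ times a sum of $p$ independent centred vectors of norm at most $2$, so its moments are bounded independently of $p$. At a good step, half of these vectors have covariance at least $(c-2\Lambda^{-2})I\ge\frac c2I$. The characteristic function of $Z$ then has modulus at most $e^{-c'|\xi|^2}$ for $|\xi|\le c'\Lambda$, with $c'=c'(c)>0$. Testing against a nonnegative function with compactly supported Fourier transform, we get Esseen's bound
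\begin{equation}\label{eq:esseen}
\PP(|Z+w|\le r\,|\,\mathcal F_i)\le C(c)\,r^2\quad\text{for all }w\in\R^2,\ r\ge\Lambda^{-1}.
\end{equation}
With $w=\Lambda^{i-1}(Y_i-z)$ we have
\[
\frac{W_{i+1}}{W_i}=\Big(\frac{1+|w|}{\Lambda^{-1}+|Z+w|}\Big)^{3/2}\le(1+|Z|)^{3/2}\Big(\frac{1+|Z+w|}{\Lambda^{-1}+|Z+w|}\Big)^{3/2}.
\]
Apply H\"older's inequality with exponents $7$ and $7/6$. Since $\frac32\cdot\frac76<2$, \eqref{eq:esseen} gives $\EE(W_{i+1}|\mathcal F_i)\le C_0W_i$ at good steps, where $C_0$ depends only on $c$. At bad steps we have the trivial bound $C_0\Lambda^{3/2}W_i$. Thus, if $n_i$ counts the bad steps before $i$, then $C_0^{-i}\Lambda^{-3n_i/2}W_i$ is a supermartingale, with initial value at most $1$.

Fix $h$ so that $C_0\le\Lambda^{0.1}$. From now on constants may depend on $c$ and $h$. If all the $X_j$ lie in $E$, then $n_m\le0.04m$. If their sum lies in $B(z,\Lambda^{-m})$, then $W_m\gtrsim\Lambda^{3m/2}$. Write $\rho=\mu|_E$ and $R=\Lambda^m=2^{1.1T}$. Markov's inequality gives
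\[
\rho^{*p}(B(z,1/R))\lesssim R^{-1.5+0.1+0.06}\le R^{-1.3}\quad\text{for all }z.
\]
By Plancherel's theorem,
\[
\int_{|\zeta|\le3R}|\widehat\rho(\zeta)|^{2p}\,d\zeta\lesssim R^{0.7}=2^{0.77T}.
\]

Let $\Exc(q)$ be the set of $t$ for which the conclusion fails. We have $\widehat{\pi_t\rho}(\xi)=\widehat\rho(\xi,t\xi)$, and $|\widehat\rho|$ is even and Lipschitz with an absolute constant. So each $t\in\Exc(q)$ satisfies
\[
\int_0^{2R}|\widehat\rho(\xi,t\xi)|^{2p}\,\xi\,d\xi\gtrsim2^{0.9T-(2p+1)\kappa T}.
\]
Take $\kappa=1/(20(2p+1))$ and integrate in $t$. This gives $|\Exc(q)|\lesssim2^{-0.08T}\le2^{-\kappa T}$.
\end{proof}

\section{From non-flatness to dyadic non-flatness}\label{sec:dyadic}

Write
\[
\Theta_k(x)=2^k\mu(B(x,2^{-k})),\qquad S_n(x)=\sum_{k=0}^n\Theta_k(x).
\]
Given $c\in(0,1)$, we say that the level $k$ is \textbf{good} for $x$ if
\[
\var(\mu,\DD_k(x))\ge c\quad\text{and}\quad\mu(\DD_k(x))\ge c\,\mu(B(x,2^{-k})).
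\]
We say that $\mu$ is \textbf{dyadic $c$-non-flat} at $x\in\supp\mu$ if the following two conditions hold.
\begin{enumerate}
\item[(D1)] For each $h\ge10$ and all large $n$, in every arithmetic progression of integers in $[0,2n]$ with difference $h$ and at least $(\log n)^{3/2}$ terms, at least $98\%$ of the terms are good for $x$.
\item[(D2)] If $\Theta_k(x)$ is bounded and $S_n(x)\to\infty$, then for all large $n$ the good levels contribute at least half of the sum $S_n(x)$.
\end{enumerate}

The core of the article is the next statement.

\begin{theorem}\label{thm:dyadic}
Let $\mu$ be a probability measure whose support has diameter at most $1$. Let $c\in(0,1)$ and $M\ge1$, and let $E$ be a Borel set. Suppose that for each $x\in E$ the measure $\mu$ is dyadic $c$-non-flat at $x$, and
\begin{equation}\label{eq:good-directions}
|\{t\in[-1,1]:\MM(\pi_t\mu)(\pi_tx)>M\}|\le1/100 .
\end{equation}
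Then $S_n(x)=O((\log n)^{124})$ for $\mu$-almost every $x\in E$.
\end{theorem}

We pass to the dyadic setting by a random translation, as in \cite[Section 4]{Shmerkin}.

\begin{lemma}\label{lem:translation}
Suppose that $\liminf_{r\to0}\beta(\mu,x,r)>\beta_0>0$, and let $c=2^{-20}\beta_0^{11}$. Then for almost every $u\in[0,1)^2$, the translate $\mu+u$ is dyadic $c$-non-flat at $x+u$.
\end{lemma}
\begin{proof}
Let $\chi_k$ be the indicator of the event that, in each coordinate of $x+u$, the binary digits in places $k+1,\dots,k+10$ are not all equal. Then $\EE\chi_k>0.995$, and variables $\chi_k$ whose indices are at least $10$ apart are jointly independent.

If $\chi_k=1$, then $\DD_k(x+u)$ contains $B(x+u,r)$ and is contained in $B(x+u,2^{11}r)$, where $r=2^{-k-10}$. At small scales $\mu$ is doubling at $x$ with constant $1/\beta_0$. It follows that every large $k$ with $\chi_k=1$ is good. Now (D1) follows from Hoeffding's inequality and the Borel--Cantelli lemma.

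Under the assumptions of (D2), $\sum_k\Theta_k^2/S_k^2<\infty$. So $\sum_k\Theta_k(\chi_k-\EE\chi_k)/S_k$ converges almost surely along each residue class modulo $10$, and Kronecker's lemma gives (D2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\pi_t(\mu|_X)$ fails to be singular for a set of $t$ of positive measure. After restricting $\mu$ to a large open ball, we may assume that it has compact support. Since $\MM(\pi_t\mu)$ is finite Lebesgue almost everywhere, there is $M$ such that
\[
\{(x,t)\in X\times\R:\MM(\pi_t\mu)(\pi_tx)\le M\}
\]
has positive measure for $d\mu\,dt$. By Lebesgue's density theorem, there is a rational interval $[t_0-\rho,t_0+\rho]$ in which the $x$-section of this set has density at least $0.995$, for all $x$ in a set $E\subset X$ of positive measure. The linear map $x\mapsto(x_1+t_0x_2,\rho x_2)$ turns this interval into $[-1,1]$.

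Next we rescale and normalize $\mu$, which only changes $M$. We also shrink $E$ so that $\liminf\beta>\beta_0$ on $E$ for some $\beta_0>0$. By Lemma \ref{lem:translation} and Fubini's theorem, Theorem \ref{thm:dyadic} applies after a translation and the removal of a null set. Since $U(\mu,x,r)\lesssim S_n(x)$ for $r\ge2^{-n}$, almost no point of $E$ lies in $X$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:porous}]
If $\gamma>1$, the potential is finite almost everywhere. If $\gamma<1$, then $X$ has full measure, so it suffices to show that $\mu$ is non-flat.

We use a theorem of Preiss \cite[Theorem 14.16]{Mattila}. For almost every $x$, if $\nu$ is a tangent measure of $\mu$ at $x$ and $z\in\supp\nu$, then $\nu-z$ and all tangent measures of $\nu$ at $z$ are tangent measures of $\mu$ at $x$. Together with the density assumption, this shows that $\nu(B(z,\rho))\le C_x\,\rho\,\nu(B(z,2))$ for all such $\nu,z$ and all $\rho\le1$.

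Suppose that $\liminf\beta(\mu,x,r)=0$. Since $\mu$ is doubling at $x$, some tangent $\nu$ has a non-zero restriction to the open unit disc that is carried by a line. By the bound just proved, this restriction is absolutely continuous with respect to length. Blowing up at a Lebesgue point, we see that length on a line through the origin is a tangent measure of $\mu$ at $x$. This contradicts weak porosity on lines, because $\e<\alpha$.
\end{proof}

\section{Proof of Theorem \ref{thm:dyadic}}\label{sec:proof}

In this section implicit constants depend only on $c$ and $M$. By \eqref{eq:good-directions},
\begin{equation}\label{eq:growth}
\mu(B(x,r))\lesssim r\quad\text{for all }x\in E,\ r>0.
\end{equation}
Let $h$ and $\kappa$ be given by Proposition \ref{prop:fourier}. We may assume that $S_n\to\infty$ on $E$. Splitting $E$ into countably many pieces, we may also assume that (D1), for this $h$, and (D2) hold from the same $n$ onwards at all points of $E$.

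Let $n$ be large, and let $T$ be the least multiple of $20h$ that exceeds $(\log n)^2$. Note that $2^{-\kappa T}$ is smaller than any fixed power of $1/n$. We will show that
\begin{equation}\label{eq:goal}
\mu\{x\in E:S_n(x)\ge T^{62}\}\le1/\log n .
\end{equation}
The theorem then follows from the Borel--Cantelli lemma along $n=2^{2^i}$, since $S_n$ increases with $n$. Assume, for a contradiction, that \eqref{eq:goal} fails.

\subsection{Construction of the family of squares}

Put $K=T^{50}$. Fix $x\in E$ with $S=S_n(x)\ge T^{62}$. By (D2) and \eqref{eq:growth}, there is a power of two $\delta$, with $1/(2n)\le\delta\lesssim1$, such that at least $S/(T\delta)$ good levels $k\in[4T,n-4T]$ satisfy $\delta\le\Theta_k(x)<2\delta$. List these levels as $k_1<\dots<k_m$, and note that $m\ge10K$.

For $i\le m-K$, let $L_i$ be the power of two with $L_i/4<k_{i+K}-k_i\le L_i/2$. For a given $L$, an interval of length $L/4$ contains at most $K$ levels $k_i$ with $L_i=L$. There are $O(\log n)$ values of $L$. Since $S\le T\delta m$, we obtain
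\[
\sum_i\sum_{|l-k_i|\le4T}\Theta_l(x)\le9T^2\delta m,\qquad
\sum_i\sum_{l=k_i}^{\min(k_i+L_i,n)}\Theta_l(x)\le KT^2\delta m .
\]
By Markov's inequality and pigeonholing, there is $L$ such that at least $S/(T^2\delta)$ of the levels $k=k_i$ satisfy $L_i=L$ and
\begin{equation}\label{eq:start}
\sum_{|l-k|\le4T}\Theta_l(x)\le T^3\delta,\qquad\sum_{l=k}^{\min(k+L,n)}\Theta_l(x)\le KT^3\delta .
\end{equation}
We call these the \textbf{starting levels} of $x$. The \textbf{successors} of a starting level $k_i$ are $k_{i+1},\dots,k_{i+K}$.

Pigeonholing once more, we find a Borel set $F\subset E$ with $\mu(F)\ge T^{-3}$, on which $\delta$ and $L$ are constant and $S_0\le S_n\le2S_0$ for some $S_0\ge T^{62}$. Put
\[
N=S_0/\delta,\qquad a=T^{-6}\delta,\qquad b=T^4\delta .
\]
For a dyadic square $Q$, let $F_Q$ be the set of $x\in F\cap Q$ for which $k(Q)$ is a starting level. Let $\QQ$ be the family of squares with $F_Q\ne\emptyset$. For $Q\in\QQ$ write
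\[
\mu_Q=\mu|_{F_Q},\qquad J(Q)=\min(k(Q)+L,n).
\]
Let $Q^*$ be the union of the squares of level $k(Q)$ whose centres lie within $2^{3T+2}\ell(Q)$ of $z_Q$. All sums over $Q$ will range over $\QQ$.

We record four properties of this family:
\begin{gather}
\mu(Q)\ge c\,\delta\,\ell(Q)\quad\text{for }Q\in\QQ,\label{eq:mass}\\
T^{-5}N\le\m:=\sum_Q\mu(F_Q)\le\sum_Q\mu(Q)\lesssim N,\label{eq:total}\\
\sum_{Q:\ j-L\le k(Q)\le j}\mu_Q\le4K\mu\quad\text{for every }j,\label{eq:overlap}\\
\int_{Q^*}\frac{d\mu(y)}{\max(|x-y|,2^{-T}\ell(Q))}\lesssim T^3\delta\quad\text{for }x\in F_Q.\label{eq:near}
\end{gather}
Only the last inequality of \eqref{eq:total} needs comment. Consider the squares of $\QQ$ that contain a given point. The smallest of them contains some $x\in F$. Each of them then forces $\Theta_{k(Q)-1}(x)\ge c\delta/2$, by \eqref{eq:mass}. So there are $O(S_0/\delta)$ of them.

Finally, for $t\in[-1,1]$ let
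\[
Z_t=\{s\in\R:\MM(\pi_t\mu)(s)\le M\}.
\]
This set is closed and non-empty. Call $Q\in\QQ$ \textbf{visible} in direction $t$ if $\dist(\pi_tz_Q,Z_t)\le10\ell(Q)$, and let $\QQ_t$ be the family of such squares. By \eqref{eq:mass}, for all $k$ and $s$,
\begin{equation}\label{eq:count}
\#\{Q\in\QQ_t:k(Q)=k,\ |\pi_tz_Q-s|\le2\ell(Q)\}\lesssim1/\delta .
\end{equation}

\subsection{Growth of the projected densities}

Let $Q\in\QQ$ and $J=J(Q)$. A direction $t\in[-1,1]$ is \textbf{heavy} for $(Q,x)$ if
\[
\mu_Q\{y:|\pi_t(y-x)|\le2^{2-J}\}>64b\,2^{-J}.
\]
Let $A_{Q,t}$ be the set of $x\in F_Q$ such that $t$ is heavy for $(Q,x)$ and $\pi_tx\in Z_t$. This set is empty unless $Q\in\QQ_t$.

\begin{lemma}\label{lem:heavy}
$\displaystyle\int_{-1}^1\sum_Q\mu(A_{Q,t})\,dt\ge\m/100$.
\end{lemma}
\begin{proof}
Let $F'_Q$ be the set of $x\in F_Q$ whose heavy directions have measure at most $1/25$. By \eqref{eq:good-directions}, it is enough to show that $\sum_Q\mu(F'_Q)\le\m/2$. Suppose not.

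Let $\nu_Q=\mu|_{F'_Q}$, and let $\tilde\nu_Q$ be obtained by spreading $\nu_Q$ uniformly over each square of level $J=J(Q)$. Let $y$ lie in the same square of level $J$ as some $x\in F'_Q$. Then $U(\tilde\nu_Q,y)\lesssim KT^3\delta$ by \eqref{eq:start}. Also, for $|t|\le1$ the density of $\pi_t\tilde\nu_Q$ at $\pi_ty$ is at most $64b$ unless $t$ is heavy for $(Q,x)$. Lemma \ref{lem:curv-upper} therefore gives
\begin{equation}\label{eq:curv-up}
\sum_Q\curv(\tilde\nu_Q)\lesssim T^{7.5}K^{1/2}\delta^2\m .
\end{equation}

For a lower bound, let $\RR_Q$ consist of the squares $\DD_l(x)$, where $x\in F'_Q$ and $l$ is a successor of $k(Q)$ for $x$. Each $R\in\RR_Q$ has $\var(\mu,R)\ge c$ and $\mu(R)\ge c\delta\ell(R)$, and its level is at most $J-4T$. By the argument used for \eqref{eq:total} and the second part of \eqref{eq:start}, no point lies in more than $O(KT^3)$ squares of $\RR_Q$. Hence
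\[
\sum_Q\sum_{R\in\RR_Q}\nu_Q(R)\ge K\m/2,\qquad\sum_Q\sum_{R\in\RR_Q}\mu(R)\lesssim KT^3N\le KT^8\m .
\]

We claim that most of these squares satisfy $\var(\tilde\nu_Q,R)\ge c/2$. Fix a large integer $s=s(c)$. Let $\mathrm{KL}(R)$ be the relative entropy of the conditional distribution of $\nu_Q$ on the $4^s$ subsquares of $R$ of level $k(R)+s$, with respect to that of $\mu$. If $R\in\RR_Q$, $\nu_Q(R)>0$ and $\var(\tilde\nu_Q,R)<c/2$, then the two distributions are at total variation distance $\gtrsim1$. So $\mathrm{KL}(R)\gtrsim1$, by Pinsker's inequality. On the other hand, put
\[
H_l=\sum_{R\subset Q,\ k(R)=l}\nu_Q(R)\log\frac{\nu_Q(R)}{\mu(R)}\in[-\mu(Q),0].
\]
Then $\sum_{k(R)=l}\nu_Q(R)\mathrm{KL}(R)=H_{l+s}-H_l$, and the sum of this over $l\ge k(Q)$ is at most $s\mu(Q)$. Thus the pairs $(Q,R)$ with $\var(\tilde\nu_Q,R)<c/2$ contribute $O(N)=O(T^5\m)$ to $\sum\sum\nu_Q(R)$. This is less than $K\m/4$, which proves the claim.

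Apply Lemma \ref{lem:curv-lower} and H\"older's inequality to the remaining pairs:
\[
\sum_Q\curv(\tilde\nu_Q)\gtrsim\delta^2\sum\frac{\nu_Q(R)^3}{\mu(R)^2}\gtrsim\delta^2\frac{(K\m)^3}{(KT^8\m)^2}=KT^{-16}\delta^2\m .
\]
Since $K^{1/2}=T^{25}$, this contradicts \eqref{eq:curv-up}.
\end{proof}

\subsection{The test functions}

Fix $Q\in\QQ$ and $t\in[-1,1]$, and write $k=k(Q)$, $J=J(Q)$. During the construction we take $z_Q$ as the origin of the plane, and correspondingly $\pi_tz_Q$ as the origin of the line.

The test function is essentially the density martingale of $\pi_t\mu_Q$, stopped when it leaves $[a,b)$. We modify it so that its $j$-th increment depends on $t$ only to finite precision. For $k+T\le j\le J$, let $t_j$ be the left endpoint of the dyadic interval of length
\[
\tau_{Q,j}=2^{k-j-T}
\]
that contains $t$. Then $|\pi_{t_j}x-\pi_tx|\le2^{-j-T}$ for $x\in Q$.

Translate the dyadic grid of $\R$ by a uniform random element of $[0,1)$. The symbols $\EE$ and $\PP$ refer to this translation, and intervals of level $j$ belong to the random grid. For $x\in F_Q$, let $I_{k+T}(x)$ be the interval of level $k+T$ containing $\pi_{t_{k+T}}x$. Inductively, let $I_j(x)$ be the half of $I_{j-1}(x)$ that contains $\pi_{t_j}x$ or, failing that, is closest to it. Define
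\[
f_j=2^j\mu_Q\{x:I_j(x)=I\}\quad\text{on each interval $I$ of level }j.
\]
For each position of the grid, $(f_j)$ is a nonnegative martingale with respect to Lebesgue measure.

An interval $I$ of level $j$, where $k+T\le j<J$, is \textbf{active} if
\[
f_j<b\text{ on }I,\qquad\pi_{t_j}\mu_Q(I)\ge a|I|,
\]
and, when $j>k+T$, its parent is active. Let $g_{k+T}=f_{k+T}$. Let $g_{j+1}$ equal $f_{j+1}$ on the active intervals of level $j$, and $g_j$ elsewhere. Define
\[
\psi_{Q,j}=\EE(g_j-g_{j-1})\quad(k+T<j\le J),\qquad\psi_Q=\sum_j\psi_{Q,j}=\EE(g_J-g_{k+T}).
\]
We now return to the original coordinates, keeping the dependence on $t$ implicit. These functions have the following properties.
\begin{enumerate}
\item[(P1)] $\psi_{Q,j}$ has integral zero and vanishes outside $B(\pi_tz_Q,2\ell(Q))$.
\item[(P2)] $|\psi_{Q,j}|\le b$, its Lipschitz constant is at most $2^{j+1}b$, and its compactly supported primitive is bounded by $2^{-j}b$.
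\item[(P3)] $|g_J-g_{k+T}|\le2b$, so $|\psi_Q|\le2b$. Also $\|\psi_Q\|_1\le2\mu(F_Q)$.
\item[(P4)] The function $\psi_{Q,j}(\cdot+\pi_tz_Q)$ does not change while $t$ ranges over a dyadic interval of length $\tau_{Q,j}$.
\end{enumerate}
The Lipschitz bound holds because the grid of level $j$ separates $s$ from $s'$ with probability at most $2^j|s-s'|$. The other properties are immediate from the construction.

\subsection{Correlation with nearby and distant mass}

Let $\sigma=\mu|_E$. Nearby mass is handled by positivity.

\begin{lemma}\label{lem:near}
$\displaystyle\int_{-1}^1\sum_{Q\in\QQ_t}\langle\psi_Q,\pi_t(\sigma|_{Q^*})\rangle\,dt\ge b\m/400$.
\end{lemma}
\begin{proof}
Fix $Q$ and $t$, and use the coordinates of the construction. Since $g_J\ge0$ and $\sigma|_{Q^*}\ge\mu_Q$,
\begin{equation}\label{eq:near-split}
\langle\psi_Q,\pi_t(\sigma|_{Q^*})\rangle\ge\EE\langle g_J,\pi_t\mu_Q\rangle-\EE\langle g_{k+T},\pi_t(\mu|_{Q^*})\rangle .
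\end{equation}
We have $g_{k+T}(\pi_ty)\le2^{k+T}\mu_Q\{x:|\pi_t(x-y)|\le2^{1-k-T}\}$. By \eqref{eq:transversal} and \eqref{eq:near}, the integral in $t$ of the last term of \eqref{eq:near-split} is $O(T^3\delta\,\mu(F_Q))$.

Call $x\in F_Q$ \emph{regular} if $\pi_{t_j}x$ and $\pi_tx$ lie in the same interval of level $j$, for every $j$. In that case $\pi_tx\in I_j(x)$ for every $j$. A given point is irregular with probability at most $n2^{-T}$. We discard three kinds of points:
\begin{itemize}
\item the irregular points;
\item the points that project into an interval of level $J-4$ in which irregular points carry more than half of the mass of $\pi_t\mu_Q$;
\item the regular points for which the first non-active interval $I=I_j(x)$, $j<J$, satisfies $\pi_{t_j}\mu_Q(I)<a|I|$.
\end{itemize}
The intervals in the last item are disjoint and lie in $[-2\ell(Q),2\ell(Q)]$. So the expected discarded mass is at most $3n2^{-T}\mu(F_Q)+4a\ell(Q)$.

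Let $x\in A_{Q,t}$. With probability $1/2$, the interval $I$ of level $J-4$ containing $\pi_tx$ also contains $B(\pi_tx,2^{2-J})$, and then $\pi_t\mu_Q(I)>4b|I|$. If in addition $x$ is not discarded, then $f_{J-4}\ge2b$ on $I$, so $I$ is not active. The first non-active interval containing $\pi_tx$ can only fail the condition $f_j<b$, and hence $g_J(\pi_tx)\ge b$. We conclude that
\[
\EE\langle g_J,\pi_t\mu_Q\rangle\ge b\big(\tfrac12\mu(A_{Q,t})-3n2^{-T}\mu(F_Q)-4a\ell(Q)\big).
\]
Sum over $Q\in\QQ_t$, integrate in $t$, and use Lemma \ref{lem:heavy}. All error terms are $O(b\m/T)$, because $a\sum_Q\ell(Q)\lesssim T^{-6}N\le\m/T$ and $T^3\delta=b/T$.
\end{proof}

For distant mass we use the following observation. Let $q$ be a square outside $Q^*$ with $\ell(q)\le\ell(Q)$. Let $D=|z_q-z_Q|$, let $v$ be the second coordinate of $z_q-z_Q$, and consider the interval
\[
W=\{t\in[-1,1]:|\pi_t(z_q-z_Q)|\le4\ell(Q)\}.
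\]
If $W\ne\emptyset$, then
\begin{equation}\label{eq:slide}
|v|\ge D/3\ge2^{3T}\ell(Q)\quad\text{and}\quad|W|\lesssim\ell(Q)/D .
\end{equation}
As $t$ varies, $\pi_t(z_q-z_Q)$ moves with velocity $v$. We also note that, by \eqref{eq:growth} and \eqref{eq:mass},
\begin{equation}\label{eq:crude}
\sum_q\frac{\mu(q)}{|z_q-z_Q|}\lesssim n,\qquad\sum_Q\ell(Q)\lesssim n^2,
\end{equation}
where $q$ ranges over all such squares of any one level.

\begin{lemma}\label{lem:far}
$\displaystyle\int_{-1}^1\sum_{Q\in\QQ_t}|\langle\psi_Q,\pi_t(\sigma|_{\R^2\setminus Q^*})\rangle|\,dt\le1$.
\end{lemma}
\begin{proof}
Write $\psi_Q=\sum_j\psi_{Q,j}$. For each $j$, partition $\R^2\setminus Q^*$ into squares $q$ of level $j-T$. By (D1), Proposition \ref{prop:fourier} applies to $E\cap q$.

First consider the terms with $t\in\Exc(q)$. By \eqref{eq:count}, $\sum_{Q\in\QQ_t}|\psi_{Q,j}|\lesssim bn/\delta\lesssim bn^2$. So these terms contribute at most a constant times
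\[
bn^2\sum_j\sum_q\mu(q)\,|\Exc(q)|\lesssim bn^32^{-\kappa T}.
\]
For the remaining terms we claim that
\begin{equation}\label{eq:far-claim}
\int_{[-1,1]\setminus\Exc(q)}|\langle\psi_{Q,j},\pi_t(\sigma|_q)\rangle|\,dt\lesssim2^{-\kappa T}b\,\mu(q)\,\ell(Q)/D .
\end{equation}
By \eqref{eq:crude}, these bounds add up to $O(bn^42^{-\kappa T})$. So the claim implies the lemma.

The integrand in \eqref{eq:far-claim} vanishes outside $W$. Let $I$ be a dyadic interval of length $\tau=\tau_{Q,j}$ that contains some $t_0\in[-1,1]\setminus\Exc(q)$. By (P4), the function $\psi=\psi_{Q,j}(\cdot+\pi_tz_Q)$ is the same for all $t\in I$. Let $\rho$ be the image of $\sigma|_q$ under $y\mapsto\pi_{t_0}(z_q-y)$. Since $\tau\ell(q)\le2^{-j-T}$, (P2) shows that for $t\in I$,
\[
\langle\psi_{Q,j},\pi_t(\sigma|_q)\rangle=(\psi*\rho)(\pi_t(z_q-z_Q))+O(2^{-T}b\mu(q)).
\]

Let $\Delta=\varphi_{2^{-j-T/20}}-\varphi_{2^{-j+T/20}}$. By (P2) again, $\|\psi-\psi*\Delta\|_\infty\lesssim2^{-T/20}b$. For $|\xi|$ outside $[2^{j-T/10},2^{j+T/10}]$ we have $|\widehat\Delta(\xi)|\lesssim2^{-T/20}$. Inside this range, $|\widehat\rho(\xi)|\le2^{-\kappa T}\mu(q)$ by Proposition \ref{prop:fourier}. Thus the Fourier transform of $\Delta*\rho$ is $O(2^{-\kappa T}\mu(q))$ everywhere. Moreover, $\Delta*\rho$ is supported on $[-2\ell(q),2\ell(q)]$.

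Let $I'$ be any interval of length $\ell(q)$. On $I'$, the function $\psi*\Delta*\rho$ depends only on the restriction of $\psi$ to $5I'$. So Cauchy--Schwarz and Plancherel give
\[
\int_{I'}|\psi*\rho|\lesssim2^{-\kappa T}b\,\mu(q)\,\ell(q).
\]
Changing variables from $t$ to $\pi_t(z_q-z_Q)$, we obtain
\[
\int_{I\cap W}|\langle\psi_{Q,j},\pi_t(\sigma|_q)\rangle|\,dt\lesssim2^{-\kappa T}b\,\mu(q)\big(|I\cap W|+\ell(q)/|v|\big).
\]
At most $2+|W|/\tau$ intervals $I$ meet $W$. By \eqref{eq:slide}, $\ell(q)/(\tau|v|)=2^{2T}\ell(Q)/|v|\le1$. Summing over $I$ proves \eqref{eq:far-claim}.
\end{proof}

The same sliding shows that the test functions are almost orthogonal to each other. Write $\Psi_t=\sum_{Q\in\QQ}\psi_Q$.

\begin{lemma}\label{lem:L2}
$\displaystyle\int_{-1}^1\|\Psi_t\|_2^2\,dt\lesssim T^{57}S_0$.
\end{lemma}
\begin{proof}
It suffices to sum $|\int\langle\psi_Q,\psi_q\rangle\,dt|$ over $Q,q\in\QQ$ with $\ell(q)\le\ell(Q)$.

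Suppose first that $q\subset Q^*$. The function $\psi_q$ has integral zero, and $\psi_Q$ has Lipschitz constant $O(2^{k(Q)+L}b)$. Hence
\[
|\langle\psi_Q,\psi_q\rangle|\lesssim b\min(1,2^{k(Q)+L-k(q)})\,\mu(F_q).
\]
By \eqref{eq:transversal}, the two supports meet only for a set of $t$ of measure $O(\ell(Q)/\max(|x-y|,\ell(Q)))$, for any $x\in F_Q$ and $y\in F_q$. By \eqref{eq:overlap} and \eqref{eq:near}, the sum over $q\subset Q^*$ is $O(bKT^3\delta\ell(Q))$. Summing over $Q$ gives $O(bKT^3N)=O(T^{57}S_0)$.

Now suppose that $q$ lies outside $Q^*$. Fix $j,j'$, and put $r=\min(2^{-j},2^{-j'})$ and $\tau=\min(\tau_{Q,j},\tau_{q,j'})$. Then $r\le2^{-T}\ell(Q)$ and $r/\tau\le2^T\ell(Q)$. While $t$ ranges over a dyadic interval $I$ of length $\tau$, the functions $\psi_{Q,j}$ and $\psi_{q,j'}$ keep their shapes and move with relative velocity $v$. Using the primitive of the one with the finer scale, we get from (P1) and (P2) that
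\[
\Big|\int_I\langle\psi_{Q,j},\psi_{q,j'}\rangle\,dt\Big|\lesssim b^2r\,\ell(q)/|v| .
\]
Sum over the at most $2+|W|/\tau$ intervals that meet $W$. By \eqref{eq:slide}, the result is $O(2^{-T}b^2\ell(Q)\ell(q)/D)$. Since $\ell(q)\lesssim n\mu(q)$, \eqref{eq:crude} shows that the sum over all $j,j',q,Q$ is $O(2^{-T}b^2n^7)$, which is negligible.
\end{proof}

\subsection{Conclusion of the proof}

Lemmas \ref{lem:near} and \ref{lem:far} show that the visible test functions correlate strongly with $\pi_t\sigma$. It remains to replace $\pi_t\sigma$ by a bounded function. We use a smooth Calder\'on--Zygmund decomposition. Fix $t$, write $d(s)=\dist(s,Z_t)$, and put
\[
G_t=(\pi_t\sigma)|_{Z_t}+\int_{\R\setminus Z_t}\varphi_{d(s)/2}(\cdot-s)\,d\pi_t\sigma(s).
\]
By the definition of $Z_t$,
\begin{equation}\label{eq:whitney}
\pi_t\mu(B(s,r))\lesssim r+d(s)\quad\text{for all }s\in\R,\ r>0 .
\end{equation}
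It follows that $G_t$ is a function with $0\le G_t\lesssim1$, and that $|G_t'|\lesssim1/d$ outside $Z_t$. Its integral is at most $1$, so $\|G_t\|_2\lesssim1$.

\begin{lemma}\label{lem:CZ}
$\displaystyle\Big|\langle\Psi_t,G_t\rangle-\sum_{Q\in\QQ_t}\langle\psi_Q,\pi_t\sigma\rangle\Big|\lesssim T^{60}$.
\end{lemma}
\begin{proof}
If $Q\notin\QQ_t$, then (P1), (P3) and the bound on $G_t'$ give
\[
|\langle\psi_Q,G_t\rangle|\lesssim\int_{F_Q}\frac{\ell(Q)}{d(\pi_tx)}\,d\mu(x).
\]
Here $\ell(Q)\le d(\pi_tx)$, so for each $x$ the sum over such $Q$ is geometric. The total is $O(1)$.

For the visible squares, fix $s\notin Z_t$ and write $d=d(s)$ and $s_2=s+3d/4$. By the definition of $G_t$ and the triangle inequality, it suffices to show that
\begin{equation}\label{eq:osc}
\sum_{Q\in\QQ_t}|\psi_Q(s_1)-\psi_Q(s_2)|\lesssim T^{60}\quad\text{whenever }|s_1-s|\le d/2 .
\end{equation}
Both points are at distance at least $d/4$ from $Z_t$, so only squares with $\ell(Q)\ge d/48$ contribute. Those with $2^{-T}\ell(Q)<d$ occupy $O(T)$ levels. By \eqref{eq:count} they contribute $O(Tb/\delta)=O(T^5)$.

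Let $Q$ be one of the other squares, of level $k$. Let $j$ be the first level $\ge k+T$ at which the random grid of $Q$ separates $s_1$ from $s_2$, and put $j^*=\max(j-1,k+T)$. Since $d/4\le|s_1-s_2|\le2d$, we have $2^{-j^*}\ge d/4$ and $\PP(j^*=i)\lesssim2^id$.

The function $g_J-g_{k+T}$ takes the same value at $s_1$ and $s_2$, unless one of these points lies in an active interval of level $j^*$. If that happens with $j^*=i$, then
\[
i-L\le k(Q)\le i\quad\text{and}\quad\pi_t\mu_Q(B(s,5\cdot2^{-i}))\ge a2^{-i}.
\]
These conditions do not involve the grid. By \eqref{eq:overlap} and \eqref{eq:whitney}, for each $i$ with $2^{-i}\ge d/4$ they hold for only $O(K/a)$ squares $Q$. By (P3), the squares under consideration contribute at most a constant times
\[
b\sum_{i:\ 2^{-i}\ge d/4}2^id\cdot\frac Ka\lesssim\frac{Kb}a=T^{60}.
\]
This proves \eqref{eq:osc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyadic}]
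By \eqref{eq:total}, $b\m\ge S_0/T$. Lemmas \ref{lem:near}, \ref{lem:far} and \ref{lem:CZ}, followed by Cauchy--Schwarz and Lemma \ref{lem:L2}, give
\[
\frac{S_0}T\lesssim T^{60}+\int_{-1}^1|\langle\Psi_t,G_t\rangle|\,dt\lesssim T^{60}+(T^{57}S_0)^{1/2}.
\]
Hence $S_0\lesssim T^{61}$. For large $n$ this contradicts $S_0\ge T^{62}$. So \eqref{eq:goal} holds, and the theorem follows.
\end{proof}

\section{Examples, remarks and open questions}\label{sec:final}

\subsection{The role of non-flatness}

In Besicovitch's theorem pure unrectifiability is enough. Here it is not. Let $\mu$ be the product of length on $[0,1]$ and a non-atomic measure $\rho$. Then $\mu(B(x,r))/r\to0$ everywhere, so $\mu$ vanishes on all rectifiable curves. For any $\e>0$ we can choose $\rho$ so that $U(\mu,x,r)\ge\log^{1-\e}(1/r)$ for typical $x$ and small $r$. Yet all projections of $\mu$ but one are absolutely continuous.

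\subsection{An example}

Fix $\eta>0$ and build a Cantor set from discs as follows. Each disc $B$, of radius $r$, contains finitely many children, whose radii and mutual distances are at least $\eta r$. No line passes within $\eta r$ of all of them, and each receives at least a fraction $\eta$ of the mass of $B$. Subject to these rules, the positions, radii and masses are arbitrary, and may differ from disc to disc.

The resulting measure is non-flat. Up to constants, its truncated potential at $x$ is the sum of the ratios of mass to radius over the discs containing $x$, down to the given scale. So if these ratios are at least $n^{-\gamma}$ in generation $n$, for some $\gamma<1$, then almost all projections are singular. If they are at most $n^{-\gamma}$ for some $\gamma>1$, then almost all are absolutely continuous. No placement of the discs can move the critical exponent.

\subsection{Open questions}\label{subsec:questions}

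\begin{question}
Can $X$ be replaced by $\{x:U(\mu,x)=\infty\}$ in Theorem \ref{thm:main}? This would settle the case $\gamma=1$ of Corollary \ref{cor:porous}.
\end{question}

\begin{question}
Does Corollary \ref{cor:porous} hold under mean porosity on lines, that is, when holes are required only at a positive proportion of scales? Lemma \ref{lem:far} is the main obstacle, since it uses non-flatness of all the distant mass.
\end{question}

\begin{question}
Is there an analogue for projections of $\R^d$ onto $m$-planes? Lemma \ref{lem:curv-upper} would need a substitute.
\end{question}

\begin{thebibliography}{99}

\bibitem{BKS} S.~Baker, O.~Khalil and T.~Sahlsten. Fourier decay from $L^2$-flattening. arXiv:2407.16699.

\bibitem{Besicovitch} A.~S. Besicovitch. On the fundamental geometrical properties of linearly measurable plane sets of points (III). {\em Math. Ann.}, 116:349--357, 1939.

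\bibitem{CDD} A.~Chang, D.~D\k{a}browski and G.~Del Nin. Favard length of non-homogeneous random disc-like Cantor sets. arXiv:2609.33557.

\bibitem{CT} A.~Chang and X.~Tolsa. Analytic capacity and projections. {\em J. Eur. Math. Soc.}, 22:4121--4159, 2020.

\bibitem{Dabrowski} D.~D\k{a}browski. Favard length and quantitative rectifiability. arXiv:2408.03919.

\bibitem{FourCorner} The Favard length of the four-corner Cantor set. Preprint, arXiv:2612.32861.

\bibitem{JMMR} K.~Jia, L.~Mangiapanello, C.~Marshall and V.~Risner. Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets. arXiv:2610.22908.

\bibitem{JM} H.~Joyce and P.~M\"orters. A set with finite curvature and projections of zero length. {\em J. Math. Anal. Appl.}, 247:126--135, 2000.

\bibitem{Kaufman} R.~Kaufman. On Hausdorff dimension of projections. {\em Mathematika}, 15:153--155, 1968.

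\bibitem{Khalil} O.~Khalil. Exponential mixing via additive combinatorics. arXiv:2305.00527.

\bibitem{Marstrand} J.~M. Marstrand. Some fundamental geometrical properties of plane sets of fractional dimensions. {\em Proc. London Math. Soc. (3)}, 4:257--302, 1954.

\bibitem{Mattila} P.~Mattila. {\em Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.

\bibitem{Melnikov} M.~S. Melnikov. Analytic capacity: a discrete approach and the curvature of measure. {\em Sb. Math.}, 186:827--846, 1995.

\bibitem{NPV} F.~Nazarov, Y.~Peres and A.~Volberg. The power law for the Buffon needle probability of the four-corner Cantor set. {\em St. Petersburg Math. J.}, 22:61--72, 2011.

\bibitem{PS} Y.~Peres and B.~Solomyak. The sharp Hausdorff measure condition for length of projections. {\em Proc. Amer. Math. Soc.}, 133:3371--3379, 2005.

\bibitem{Shmerkin} P.~Shmerkin. The dimension of weakly mean porous measures: a probabilistic approach. {\em Int. Math. Res. Not.}, 2012.

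\bibitem{Tao} T.~Tao. A quantitative version of the Besicovitch projection theorem via multiscale analysis. {\em Proc. London Math. Soc. (3)}, 98:559--584, 2009.

\bibitem{Tasso} E.~Tasso. Besicovitch--Federer projection theorem for measures. arXiv:2511.12636.

\end{thebibliography}

\end{document}
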